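\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SA}{\mathcal{A}}
\newcommand{\SJ}{\mathcal{J}}
\newcommand{\SK}{\mathcal{K}}
\newcommand{\SO}{\mathcal{O}}
\newcommand{\SP}{\mathcal{P}}
\newcommand{\SR}{\mathcal{R}}
\newcommand{\SU}{\mathcal{U}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\HConf}{\operatorname{H-Conf}}
\renewcommand{\Pr}{{\operatorname{Pr}}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
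\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\numberwithin{equation}{section}

\title{Convex integration with avoidance for non-open relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Mart\'inez-Aguinaga and del Pino proved the full $h$-principle for open differential relations that are ample up to avoidance. We drop openness and determine the homotopy type of spaces of $C^\infty$ solutions of underdetermined systems of partial differential equations.

The answer depends on the second fundamental form of the relation along principal directions. If this form takes both signs in every conormal direction, the full $h$-principle holds; open relations are the case of codimension zero. If its values merely span the normal space, the parametric $h$-principle holds on closed manifolds for those solutions that carry no Legendre--Hadamard multiplier. Conversely, for a real-analytic relation, a single definite conormal produces rigid solutions.

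As an application, we classify hyperbolic $(4,6)$ distributions with prescribed discriminant and $(8,10)$ distributions with prescribed generic non-elliptic symbol.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Convex integration and openness}

Convex integration \cite{Na54,Gr73,Gr86} solves a differential relation $\SR\subset J^r(X)$, where $X\to M$ is a fibre bundle, by adding fast oscillations to a section. An oscillation in a given codirection moves the $r$-jet within a principal subspace, and suitable oscillations exist when $\SR$ meets that subspace in an ample set. J.~Mart\'inez-Aguinaga and \'A.~del Pino showed that ampleness is needed only for generic configurations of codirections:

\begin{theorem}[{\cite[Theorem 1.2]{MP}}]\label{thm:MP}
Every open relation that is ample up to avoidance satisfies the full $C^0$-close $h$-principle.
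\end{theorem}

They deduced the classification of hyperbolic $(4,6)$ distributions, and L.~Mayther \cite{Ma} applied their theorem to stable forms. Openness is what absorbs the error left by each oscillation. If $\SR$ is a system of equations, the errors have to be removed by an infinite iteration. The classical schemes of Gromov \cite[Section 2.4]{Gr86} and Spring \cite{Sp83} then give solutions of class $C^r$, and those of M\"uller and \v{S}ver\'ak \cite{MS} give Lipschitz ones. See \cite[2.4.12]{Gr86} and \cite{Sp91} for the problem of their regularity. Nash's implicit function theorem does give smooth solutions \cite{Na56}, \cite[Section 2.3]{Gr86}, but it requires an inverse for the linearised operator, and the general $h$-principles derived from it concern open manifolds or need extra dimensions.

For the homotopy type there is a further difficulty. As with horizontal curves \cite{BH,AS}, a system may have rigid solutions, which are invisible at the formal level. An extension of Theorem \ref{thm:MP} to equations must either rule them out or single them out. We do the former under one hypothesis and the latter under a weaker one.

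\subsection{Statement of the main result}

The fibres of $J^r(X)\to J^{r-1}(X)$ are affine spaces modelled on $V=\Sym^rT^*M\otimes W$, where $W$ is the vertical tangent space of $X$. A covector $\lambda\neq0$ defines the principal direction $\Pr_\lambda=\lambda^r\otimes W$, whose elements are called \emph{principal}.

A \textbf{smooth relation} is a submanifold $\SR\subset J^r(X)$, of any codimension, such that $\SR\to J^{r-1}(X)$ is a submersion. For $F\in\SR$, let $T_F\subset V$ be the tangent space to the fibre of $\SR$ through $F$, and let $N_F=V/T_F$. This is also the normal space of $\SR$. Being a submanifold of an affine space, the fibre has a second fundamental form
\[ \II_F:T_F\times T_F\longrightarrow N_F. \]
We say that $\lambda$ is \textbf{non-characteristic} at $F$ if $\Pr_\lambda\to N_F$ is onto.

\begin{definition}\label{def:cone}
Let $\SP_F\subset N_F$ be the interior of the convex cone generated by the vectors $\II_F(v,v)$, with $v\in T_F\cap\Pr_\lambda$ and $\lambda$ non-characteristic. The relation is \textbf{non-degenerate} if $\SP_F\neq\emptyset$ for all $F$, and \textbf{concave} if $\SP_F=N_F$ for all $F$.

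A solution $f$ is \textbf{regular} if the linearisation $L_f$ of $\SR$ at $f$ maps some infinitesimal variation $\dot f$ to a section of $\SP$. That is, $L_f\dot f(x)\in\SP_{j^rf(x)}$ for all $x\in M$.
\end{definition}

Thus non-degeneracy means that the vectors $\II_F(v,v)$ span $N_F$, and concavity means that every non-zero conormal takes both signs on them. All solutions of a concave relation are regular. On a closed manifold, regularity is a $C^r$-open condition, and it is equivalent to the absence of Legendre--Hadamard multipliers (Lemma \ref{lem:multiplier}).

Ampleness up to avoidance carries over to smooth relations, once we ask the codirections in the template to be non-characteristic (Definition \ref{def:template}). Our main theorem is:

\begin{theorem}\label{thm:main}
Let $\SR$ be a smooth relation that is ample up to avoidance.
\begin{itemize}
\item[(i)] If $\SR$ is concave, its $C^\infty$ solutions satisfy the full $C^0$-close $h$-principle.
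\item[(ii)] If $\SR$ is non-degenerate and $M$ is closed, the inclusion of the regular $C^\infty$ solutions into the formal solutions is a weak homotopy equivalence. The homotopies involved can be taken to be $C^0$-small.
\end{itemize}
\end{theorem}

Spaces of solutions carry the $C^\infty$-topology. An open relation has $N=0$ and is therefore concave, so (i) contains Theorem \ref{thm:MP}. We assume neither ellipticity nor any solvability of the linearised equation.

\subsection{Where is rigidity?}

One would like to delete the word ``open'' from Theorem \ref{thm:MP} and add nothing in its place. This is impossible. In fact, concavity is close to being necessary:

\begin{theorem}\label{thm:rigid}
Let $\SR$ be a real-analytic smooth relation, and let $F\in\SR$ admit a non-characteristic covector. Suppose some $\eta\in N_F^*$ satisfies $\eta(\II_F(v,v))>0$ for every non-zero principal $v\in T_F$. Then there is a solution over a ball that is $C^r$-isolated among the solutions agreeing with it near the boundary. The full $C^0$-close $h$-principle fails over this ball.
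\end{theorem}

Neither regularity nor non-degeneracy can be omitted from (ii); see Examples \ref{ex:spiral} and \ref{ex:Lewy}. Three questions are left open. We do not decide the semi-definite case lying between Theorems \ref{thm:main}(i) and \ref{thm:rigid}. We do not treat relations that curve only to higher order. Lastly, statement (ii) is relative in the parameter but not in the domain.

\subsection{Applications in the study of distributions}

Let $\xi$ be a distribution of rank $2l$ and corank $2$. Its curvature is the pencil of $2$-forms $\omega(a)=da|_\xi$, for $a\in\xi^\perp$. The Pfaffian $P(a)=\Pf\omega(a)$ is a binary form of degree $l$. It is well defined up to scale and linear changes of variables; we call forms related in this way \emph{equivalent}. If $l=2$ and $M$ is Riemannian, the determinant of $P$ is a well-defined function, and $\xi$ is hyperbolic when this function is negative.

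\begin{theorem}\label{thm:dist}
The full $C^0$-close $h$-principle holds for each of the following classes of smooth distributions:
\begin{itemize}
\item[(a)] Those of rank $4$ in a Riemannian $6$-manifold that satisfy $\det P=-\Delta$, where $\Delta$ is any given smooth positive function.
\item[(b)] Those of rank $8$ in a $10$-manifold whose Pfaffian is everywhere equivalent to $P_0$, where $P_0$ is any given real quartic with simple roots, at least one of them real.
\end{itemize}
\end{theorem}

The formal data of hyperbolic distributions retract onto those in (a) by rescaling $\omega$. By \cite[Theorem 1.8]{MP}, the distributions in (a) therefore include into all the hyperbolic ones as a weak homotopy equivalence.

By the Kronecker--Weierstrass normal form, a pencil whose Pfaffian has simple roots is determined by that Pfaffian. So (b) classifies the distributions whose nilpotentisation is modelled on one fixed Lie algebra, and shows that every parallelisable $10$-manifold carries them. This is an equation, since it fixes the cross-ratio of the roots. The $h$-principles of \cite{MP,JZ} for corank $2$ concern open conditions.

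\subsection{Structure of the paper}

Section \ref{sec:jets} fixes the setting. In Section \ref{sec:bounds} we construct approximate solutions whose jets stay in a fixed compact set. In Section \ref{sec:correction} we correct them to smooth solutions, continuously in families, even where the error tends to zero. These two steps are combined in Section \ref{sec:proof}, where convex integration is applied to a solution and a variation of it simultaneously. Section \ref{sec:rigid} contains the negative results, and Section \ref{sec:dist} the proof of Theorem \ref{thm:dist}.

\section{Jets and relations}\label{sec:jets}

\subsection{Families}

Throughout, $K$ is a compact manifold, possibly with boundary, and $y=(x,k)$ is a point of $M\times K$. A \emph{family of smooth sections} depends continuously on $k$ in the $C^\infty$-topology. Derivatives and jets are taken along $M$ only. A \emph{family of formal solutions} is a continuous map $F:M\times K\to\SR$ covering the projection to $M$.

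The \emph{full $C^0$-close $h$-principle} is the following statement. If $F$ is the $r$-jet of a family of smooth solutions near a closed set $A\subset M\times K$, then $F$ is homotopic to a family of smooth solutions, by a homotopy that is constant near $A$ and moves the underlying sections arbitrarily little.

\subsection{Avoidance templates}

A subset of an affine space is \emph{ample} if the convex hull of each of its path components is the whole space. We write $\Pr_{\lambda,F}=F+\Pr_\lambda$, and $\HConf(TM)$ for the bundle of finite sets of hyperplanes in the fibres of $TM$.

\begin{definition}\label{def:template}
A \textbf{template} for a smooth relation $\SR$ is an open set $\SA\subset\SR\times_M\HConf(TM)$ whose slices $\SA(\Xi)\subset\SR$ and $\SA(F)\subset\HConf(T_xM)$ satisfy:
\begin{itemize}
\item[I.] If $\Xi'\subset\Xi$, then $\SA(\Xi)\subset\SA(\Xi')$.
\item[II.] If $F\in\SA(\Xi)$ and $\ker\lambda\in\Xi$, then $\lambda$ is non-characteristic at $F$, and $\SA(\Xi)\cap\Pr_{\lambda,F}$ is ample.
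\item[III.] Each $\SA(F)$ is dense.
\end{itemize}
We say that $\SR$ is \textbf{ample up to avoidance} if it admits a template and, in case $r\geq2$, the submersion $\SR\to J^{r-1}(X)$ is ample up to avoidance as an open over-relation \cite[Definition 4.2]{MP}.
\end{definition}

For open relations this is the notion of \cite{MP}. The last condition is used only through \cite[Theorem 5.1]{MP}, which gives the full $C^0$-close $h$-principle for open over-relations that are ample up to avoidance. Here it says that any family of formal solutions can be deformed, relatively and moving the underlying sections arbitrarily little, until it lies over $j^{r-1}f$ for a family of smooth sections $f$. For $r=1$ this is just smooth approximation.

\subsection{Reduction to Euclidean targets}\label{ssec:reduction}

Embed $X$ fibrewise in $M\times\R^q$, and let $\varpi$ be the projection of a fibrewise tubular neighbourhood onto $X$. The induced map of $r$-jets is a submersion. It is affine and onto on each fibre over $(r-1)$-jets, and it maps principal subspaces onto principal subspaces. Hence the preimage of $\SR$ inherits the template, has the same $N$ and $\SP$, and its regular solutions are the solutions projecting to regular ones.

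We may thus assume that $\SR$ lies in the vector bundle $J=J^r(M,\R^q)$. We fix metrics and identify $N_F$ with $T_F^\perp\subset V$. Every $z$ near $\SR$ can be written uniquely as
\[ z=\pi(z)+\Phi(z),\qquad \pi(z)\in\SR,\quad \Phi(z)\in N_z:=N_{\pi(z)}\text{ small}. \]
Primes denote derivatives along the fibres of $J\to M$. Then $L_f\dot f=\Phi'(j^rf)\,j^r\dot f$.

\subsection{Regular solutions}

Every $E\in\SP_F$ is a combination, with positive coefficients, of finitely many generators $\II_F(v,v)$ that span $N_F$. These generators persist at nearby points, because their covectors are non-characteristic. Hence $\SP$ is open in $N$.

\begin{lemma}\label{lem:multiplier}
Let $M$ be closed and $\SR$ non-degenerate. A solution $f$ fails to be regular if and only if there is a non-zero $N^*$-valued measure $\psi$ that satisfies $L_f^*\psi=0$ and is non-negative on sections of $\SP$.
\end{lemma}
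\begin{proof}
The continuous sections of $\SP$ along $j^rf$ form a non-empty open convex cone. By Hahn--Banach, this cone misses the image of $L_f$ exactly when such a $\psi$ exists.
\end{proof}

The sign condition on the multiplier $\psi$ is that of Legendre--Hadamard. In particular, $f$ is regular whenever $L_f$ has dense image.

\section{Convex integration with bounds}\label{sec:bounds}

The point of the next statement is that $C$ does not depend on $\varepsilon$.

\begin{proposition}\label{prop:bounds}
Suppose $\SR$ admits a template. Let $F$ be a family of formal solutions lying over $j^{r-1}f$ and equal to $j^rf$ near a closed set $A\subset M\times K$. Let $B\subset M\times K$ be compact. Then there is a compact set $C\subset\SR$ such that, for every $\varepsilon>0$, there are families $g$ of smooth sections and $G$ of formal solutions satisfying:
\begin{itemize}
\item $G$ is homotopic to $F$ through formal solutions lying over $j^{r-1}f$. Near $A$ the homotopy is constant and $g=f$.
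\item Over $B$, the family $G$ takes values in $C$ and $|j^rg-G|<\varepsilon$.
\end{itemize}
\end{proposition}

\subsection{Jiggling}

The following lemma, and the colouring idea in its proof, come from \cite[Proposition 5.4]{MP}. We include the argument because $\SR$ is not open.

\begin{lemma}\label{lem:jiggling}
There are finitely many closed balls $B_i\subset M\times K$, whose interiors cover $B$, and smooth functions $\phi_{ij}$ on $M$, such that:
\begin{itemize}
\item Over $B_i$, the tensors $\{(d\phi_{ij})^r\}_j$ form a basis of $\Sym^rT^*M$.
\item For each $y$, the hyperplanes in $\Xi(y)=\{\ker d\phi_{ij}: y\in B_i\}$ are distinct (unless $\dim M=1$), and $\Xi(y)\in\SA(F(y))$.
\end{itemize}
\end{lemma}
\begin{proof}
The case $\dim M=1$ is immediate. Otherwise, embed $M$ in a Euclidean space. A \emph{block} is a list of linear functions on it, of length $\operatorname{rank}\Sym^rT^*M$. A tuple of blocks is \emph{good} at $y$ if each block gives a basis at $x$ and all the hyperplanes together are distinct and belong to $\SA(F(y))$. Goodness is open in the tuple and $y$ jointly, and dense for each $y$.

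There is an integer $D$ with the following property. For all small $\varrho$, we can cover $B$ by balls of radius $\varrho$ centred in $B$, each centre having fewer than $D$ others within distance $4\varrho$. We can then use $D$ colours so that no ball meets two balls of the same colour.

By compactness, for every $\epsilon>0$ there is $\epsilon'>0$ as follows. Given $y\in B$ and at most $D$ blocks of sup-norm at most $1$, we can move the blocks by less than $\epsilon$ so that the resulting tuple, and all its $\epsilon'$-perturbations, are good on the $\epsilon'$-ball around $y$. Put $\epsilon_1=1/4$ and $\epsilon_{c+1}=\min(\epsilon_c,\epsilon_c')/4$, and take $\varrho<\min_{c\leq D}\epsilon'_c$.

Assign the zero block to each ball. For $c=1,\dots,D$, and for each ball $B_i$ of colour $c$, move in this way, with $\epsilon=\epsilon_c$, the blocks of all the balls that meet $B_i$. Different balls of colour $c$ involve different blocks. The later moves add up to less than $\epsilon'_c$, so goodness on $B_i$ is preserved. Property I concludes the proof.
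\end{proof}

\subsection{Proof of Proposition \ref{prop:bounds}}

Let $\SU\subset\SR\times K$ consist of the pairs $(z,k)$, with $z$ over $x$, such that $z\in\SA(\Xi(x,k))$. It is open, by Property I and because the $B_i$ are closed. It contains $F$. Using a partition of unity, we write
\[ F-j^rf=\sum_{i,j}(d\phi_{ij})^r\otimes w_{ij}\qquad\text{over }B, \]
where $w_{ij}$ is continuous, supported in the interior of $B_i$, and zero near $A$.

Starting from $(g,G)=(f,F)$, we remove these terms one at a time, with arbitrarily small errors. Assume inductively that, over $\bigcup B_i$, the family $G$ takes values in a compact set $C_0\subset\SU$ that does not depend on $\varepsilon$. Let the next term be $\lambda^r\otimes w$, where $\lambda=d\phi$ belongs to the ball $B_i$.

\subsubsection{Paths}
Take $z\in C_0$ over $B_i$. By Property II, there is a path in $\SU\cap\Pr_{\lambda,z}$, starting at $z$, whose convex hull contains $z+\lambda^r\otimes u$ for all $|u|\leq\max|w|+1$. Along this path $\SR$ is transverse to the principal subspaces, so the path extends to a continuous family of paths for nearby $z$.

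Finitely many such families suffice to cover $C_0|_{B_i}$. We run through each of them, up to a time given by a cut-off function of $z$, and back, and we concatenate. This gives paths
\[ \tau\longmapsto z+\lambda^r\otimes u_z(\tau)\in\SU,\qquad \tau\in[0,1],\quad u_z(0)=0, \]
continuous in $z\in C_0|_{B_i}$, such that the convex hull of $u_z$ contains all the values of $-w$. Adding their images to $C_0$ gives the next compact set, which is again independent of $\varepsilon$.

\subsubsection{Loops}
Fix $\epsilon>0$. A partition of unity gives finitely many times $\tau_\alpha$ and continuous convex weights $\rho_\alpha(y)$ with
\[ \Big|\sum_\alpha\rho_\alpha(y)\,u_{G(y)}(\tau_\alpha)+w(y)\Big|<\epsilon. \]
Outside a small neighbourhood of $\supp w$ we put all the weight on the time $0$. Consider the step function of $\theta\in\R/\Z$ that equals $\tau_\alpha$ on an interval of length $\rho_\alpha(y)$. Mollifying it in $\theta$ gives a continuous function $\tau(y,\theta)$ such that $u_{G(y)}(\tau(y,\theta))+w(y)$ has $\theta$-mean of norm less than $2\epsilon$. We approximate this last expression, within $3\epsilon$, by a smooth function $\beta(y,\theta)$ of zero mean, supported near $\supp w$.

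\subsubsection{Oscillations}
Let $\partial_\theta^{-r}$ denote the $r$-fold primitive of zero mean. For large $\Lambda$, put
\[ g_1=g+\Lambda^{-r}(\partial_\theta^{-r}\beta)(y,\Lambda\phi),\qquad G_1=G+\lambda^r\otimes u_G(\tau(y,\Lambda\phi)). \]
Scaling $\tau$ down to zero joins $G_1$ to $G$. The difference $G_1-j^rg_1$ equals $G-j^rg-\lambda^r\otimes w$, up to an error that is arbitrarily small if $\epsilon$ is small and then $\Lambda$ is large. This completes the inductive step. \qed

\section{Correcting the error}\label{sec:correction}

\subsection{The statement}

Let $z_0$ and $z$ be nearby jets, close to $\SR$ and over the same point of $M$. Let $\Psi(z_0,z)$ be the orthogonal projection of $\Phi(z)$ to $N_{z_0}$. Then $\Psi(z_0,z_0)=\Phi(z_0)$, and $\Psi(z_0,z)=0$ if and only if $z\in\SR$. We write $\Psi'$ and $\Psi''$ for derivatives in $z$. Differentiating twice along a curve in a fibre of $\SR$ gives
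\begin{equation}\label{eq:II}
\Psi''(F,F)(v,v)=-\II_F(v,v),\qquad v\in T_F.
\end{equation}

\begin{proposition}\label{prop:correction}
For every compact $\SK\subset\SP$ there are $\rho,\delta_*>0$ with the following property. Suppose we are given:
\begin{itemize}
\item A family of smooth sections $f_0$, with $z_0=j^rf_0$.
\item An open set $U\subset M\times K$ and a family $E$ of smooth sections of $N_{z_0}$, compactly supported in $U$, such that $(z_0,E)$ is within $\rho$ of $\SK$ on $U$.
\item A number $0<\delta_0\leq\delta_*$ and a continuous function $s:K\to[0,\delta_0]$.
\end{itemize}
Then there is a family of smooth sections $f$ with
\[ \Psi(z_0,j^rf)=\Phi(z_0)-sE\quad\text{on }U,\qquad |j^rf-z_0|\leq\delta_0^{1/4}. \]
It equals $f_0$ outside a compact subset of $U$ and wherever $s=0$.
\end{proposition}

It is essential that $\delta_*$ does not depend on the derivatives of $z_0$ and $E$. We remove the error using the quadratic part of $\Psi$. The linear part is inverted only on non-characteristic oscillations, where this can be done to any order by a WKB expansion. For this reason the frequencies can grow more slowly than any power of the inverse amplitudes, and the limit is smooth.

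Leaving a reserve of error for the next stage is an idea of Nash \cite{Na54}. The use of smoothing follows \cite{Na56,CDS}, and the repeated absorption of lower order errors is modelled on K\"all\'en \cite{Ka}.

\subsection{Wave data}

We first fix, for $p=1,\dots,d$:
\begin{itemize}
\item A smooth function $\phi_p$ on $M$. We set $\lambda_p=d\phi_p$ and $\sigma_p=\Psi'(z_0,z)(\lambda_p^r\otimes\,\cdot\,)$.
\item Smooth linear maps $I_p(z_0,z):N_{z_0}\to\R^q$, with $\sigma_pI_p=\Id$ on a closed set $Q_p$ of pairs $(z_0,z)$.
\item A smooth function $w_p(z_0,z,E)\in\R^q$, vanishing unless $(z_0,z)\in Q_p$.
\end{itemize}
We require that, on a compact neighbourhood $Q$ of $\{(F,F,E):(F,E)\in\SK\}$,
\begin{equation}\label{eq:data}
\sigma_pw_p=0,\qquad \tfrac12\sum_p\Psi''(\lambda_p^r\otimes w_p,\lambda_p^r\otimes w_p)=-E.
\end{equation}

To construct these data near a point $(F,E)\in\SK$, write $E$ as a positive combination of spanning generators of $\SP_F$. Their covectors are non-characteristic, so the right inverses $I_p$ exist nearby, and the vectors $w_p$ extend to smooth sections of $\ker\sigma_p$. By \eqref{eq:II} and the spanning property, the positive coefficients extend smoothly as well, and we absorb their square roots into the $w_p$. Finally, we take a finite cover of $\SK$ and multiply the local $w_p$ by cut-offs whose squares add up to $1$.

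We choose $\rho$ and $\delta_*$ so small that all the triples used below lie in $Q$.

\subsection{The induction}

Write $\|u\|_{C^j}=\sup|j^ju|$, and put
\[ \delta_{n+1}=\delta_n^{6/5},\qquad s_n=\min(s,\delta_n),\qquad D(f)=\Psi(z_0,j^rf)-\Phi(z_0)+sE. \]
We want to solve $D(f)=0$. We construct families $f_n$, scales $\ell_n\leq1$ and integers $b_n\geq1$ such that:
\begin{itemize}
\item[(a)] $\|f_n-f_{n-1}\|_{C^r}\leq\delta_{n-1}^{1/3}$ if $n\geq1$.
\item[(b)] $\|f_n-f_0\|_{C^{r+j}}\leq\ell_n^{-j}$ for $1\leq j\leq2b_n$.
\item[(c)] $|D(f_n)-s_nE|\leq\delta_n^{6/5}$.
\item[(d)] $f_n=f_0$ where $s\leq\delta_n$, and also outside the $(\ell_0+\dots+\ell_{n-1})$-neighbourhood of $\supp E$.
\end{itemize}
These hold for $n=0$. The scales will satisfy $\ell_{n+1}\leq\ell_n/2$. Taking $\ell_0$ small, everything therefore happens in a fixed compact neighbourhood of $\supp E$ in $U$, and norms are taken there.

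\begin{lemma}\label{lem:stage}
For each $b\geq1$ there are $\delta_*(b)>0$ and $j_*(b)$, depending otherwise only on $\SK$, with the following property. Suppose \textup{(a)--(d)} hold up to $n$, with $b_n=b$, and
\begin{equation}\label{eq:threshold}
\delta_n\leq\delta_*(b),\qquad \|z_0\|_{C^j},\ \|E\|_{C^j}\leq\ell_n^{-j}\quad\text{for }1\leq j\leq j_*(b).
\end{equation}
Then there is $f_{n+1}$ satisfying \textup{(a)--(d)}, with $\ell_{n+1}=\ell_n\delta_n^{(d+2)/b}$ and with either choice of $b_{n+1}\in\{b,b+1\}$.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:stage}}

Write $\delta=\delta_n$, $\ell=\ell_n$, $t=\delta^{1/b}$ and $\bar\ell=t\ell$. The notation $u=O(\epsilon)$ will mean that $\|u\|_{C^j}\leq C\epsilon\,\bar\ell^{-j}$ for all $j$ up to an order that we may prescribe in terms of $b$. Constants depend only on $b$ and $\SK$. The argument has a number of steps bounded in terms of $b$, each of which loses finitely many derivatives; this determines $j_*(b)$. Whenever $t$ has to be small compared with a constant, we decrease $\delta_*(b)$.

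\subsubsection{Smoothing}
Let $S$ be convolution, in charts, at scale $\bar\ell$, with a compactly supported kernel of integral $1$ whose moments of orders $1$ to $2b$ vanish. Put $\bar f=f_0+S(f_n-f_0)$ and $z=j^r\bar f$. By (a) and (b),
\[ z=O(1),\qquad \|\bar f-f_n\|_{C^r}\leq Ct^{2b}=C\delta^2. \]
Hence any fixed smooth function of $(z_0,z,E)$ is $O(1)$.

The remainder $Y=D(\bar f)-s_nE$ is $O(1)$, and $|Y|\leq2\delta^{6/5}$. The interpolation inequality $\|Y\|_{C^j}\leq C\|Y\|_{C^0}^{5/6}\|Y\|_{C^{6j}}^{1/6}$ shows that $Y=O(\delta)$. By (d), $Y$ vanishes where $s\leq\delta$. Define
\[ a=\sqrt{s_n-s_{n+1}},\qquad \tilde E=E+\frac{Y}{\delta-\delta_{n+1}}. \]
Where $s>\delta$ we have $a^2=\delta-\delta_{n+1}$. Consequently,
\begin{equation}\label{eq:split}
D(\bar f)=s_{n+1}E+a^2\tilde E,\qquad \tilde E=O(1),\qquad |\tilde E-E|\leq4\delta^{1/5}.
\end{equation}
Note that $a\leq\delta^{1/2}$, and that $a$ depends only on the parameter $k$.

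\subsubsection{Profiles}
A \emph{profile} is a real trigonometric polynomial
\[ u=\sum_{\kappa\in\Z^d}u_\kappa(y)\,e^{i\kappa\cdot\theta} \]
of degree bounded in terms of $b$, such that $u_\kappa$ is supported in $\{(z_0,z)\in Q_p\}$ whenever $\kappa_p\neq0$. Products of profiles are profiles. We write $\langle u\rangle=u_0$ for the mean, and apply the notation $O(\cdot)$ to each coefficient.

Set $\nu_p=t^{-p}/\bar\ell$ and $\phi_\kappa=\sum_p\kappa_p\nu_p\phi_p$. For $\kappa\neq0$, let $p=p(\kappa)$ be the largest index with $\kappa_p\neq0$. To an $\R^q$-valued profile of zero mean we associate a function $[u]$ and a $J$-valued profile $\SJ u$:
\[ [u]=\sum_\kappa(i\kappa_p\nu_p)^{-r}u_\kappa e^{i\phi_\kappa},\qquad (\SJ u)_\kappa=(i\kappa_p\nu_p)^{-r}e^{-i\phi_\kappa}j^r(u_\kappa e^{i\phi_\kappa}). \]
Then $j^r[u]$ is the value of $\SJ u$ at $\theta_p=\nu_p\phi_p$. We have $d\phi_\kappa=\kappa_p\nu_p(\lambda_p+O(t))$ and $\bar\ell\nu_p\geq1/t$, so the Leibniz rule gives
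\begin{equation}\label{eq:WKB}
(\SJ u)_\kappa=\lambda_{p(\kappa)}^r\otimes u_\kappa+O(t\epsilon)\qquad\text{if }u=O(\epsilon).
\end{equation}

Define the linear and quadratic parts
\[ Lu=\Psi'(z_0,z)\SJ u,\qquad \mathsf q(u)=\tfrac12\Psi''(z_0,z)(\SJ u,\SJ u). \]
For an $N_{z_0}$-valued profile $v$ of zero mean, let $(Iv)_\kappa=I_{p(\kappa)}v_\kappa$. By \eqref{eq:WKB}, the operator $\Id-LI$ gains a factor $t$. Thus $L^-=I\sum_{j<b}(\Id-LI)^j$ satisfies
\begin{equation}\label{eq:inverse}
L^-v=O(\epsilon),\qquad LL^-v=v+O(\delta\epsilon)\qquad\text{if }v=O(\epsilon).
\end{equation}
Both $L$ and $L^-$ act on each harmonic separately, and neither enlarges supports.

\subsubsection{Prescribing the mean}
We construct sections $E_h=\tilde E+O(t^{1/2})$ of $N_{z_0}$, for $0\leq h\leq2b$, starting with $E_0=\tilde E$. Given $E_h$, put $c_h=E_h-t^{1/2}\tilde E$. Let $\chi_h=O(1)$ be a cut-off on $M\times K$ that equals $1$ on $\supp E_h\cup\supp\tilde E$ and is supported within $\bar\ell$ of this set. Define
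\[ v_h=\sqrt2\,\chi_h\sum_pw_p(z_0,z,c_h)\cos((h+1)\theta_p),\qquad u_h=v_h-L^-Lv_h. \]
By \eqref{eq:data} and \eqref{eq:WKB}, $Lv_h=O(t)$. Hence $u_h=v_h+O(t)$ and $Lu_h=O(\delta)$. Using \eqref{eq:data} again,
\[ \langle\mathsf q(u_h)\rangle=-\chi_h^2c_h+O(t)=-c_h+O(t). \]
We can therefore continue with
\[ E_{h+1}=t^{-1/2}\big(E_h+\langle\mathsf q(u_h)\rangle\big)=\tilde E+O(t^{1/2}). \]

Let $u=\sum_{h<2b}t^{h/4}u_h$. Different $u_h$ have no harmonic in common, so the cross terms of $\mathsf q(u)$ have zero mean. The remaining sum telescopes:
\[ \langle\mathsf q(u)\rangle=\sum_{h<2b}t^{h/2}(t^{1/2}E_{h+1}-E_h)=t^bE_{2b}-\tilde E=-\tilde E+O(\delta). \]
Put $u'=-L^-\big(\mathsf q(u)-\langle\mathsf q(u)\rangle\big)$. Then $u$ and $u'$ are $O(1)$, and by \eqref{eq:inverse},
\begin{equation}\label{eq:quadratic}
Lu=O(\delta),\qquad \mathsf q(u)+Lu'=-\tilde E+O(\delta).
\end{equation}

\subsubsection{End of the stage}
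Define $f_{n+1}=\bar f+a[u]+a^2[u']$. Expand $\Psi$ to second order at $z$. Equations \eqref{eq:split} and \eqref{eq:quadratic} give
\[ |D(f_{n+1})-s_{n+1}E|\leq C\delta^{3/2}\leq\delta^{36/25}=\delta_{n+1}^{6/5}, \]
which is (c). Property (a) holds because $\|f_{n+1}-f_n\|_{C^r}\leq C\delta^{1/2}$. For $1\leq j\leq2b+2$ we have
\[ \|f_{n+1}-f_0\|_{C^{r+j}}\leq C\nu_d^j\leq(\nu_d/t)^j=\ell_{n+1}^{-j}, \]
which is (b). Where $s\leq\delta_{n+1}$, we have $a=0$ and $\bar f=f_0$. Supports have grown by at most $C\bar\ell\leq\ell$. This proves (d). Every operation we used is continuous in $k$. \qed

\subsection{Proof of Proposition \ref{prop:correction}}

Take $\delta_*\leq\delta_*(1)$ and $b_0=1$, and choose $\ell_0$ so small that \eqref{eq:threshold} holds. Apply Lemma \ref{lem:stage} repeatedly. Set $b_{n+1}=b_n+1$ whenever $\delta_{n+1}$ and $\ell_{n+1}$ satisfy \eqref{eq:threshold} for $b_n+1$, and set $b_{n+1}=b_n$ otherwise.

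Since $\delta_n$ and $\ell_n$ tend to zero, $b_n\to\infty$. Since $\log\delta_n$ grows geometrically,
\[ \log\ell_{n+1}=\log\ell_0+(d+2)\sum_{i\leq n}\frac{\log\delta_i}{b_i}=o(|\log\delta_n|). \]
Interpolating between (a) and (b) gives, for $j\leq b_n$,
\[ \|f_{n+1}-f_n\|_{C^{r+j}}\leq C_j\,\delta_n^{1/6}\,\ell_{n+1}^{-j}. \]
This is summable in $n$ for each $j$. So $f_n$ converges in $C^\infty$, uniformly in $k$, to a family $f$. By (c), $D(f)=0$. The remaining claims follow from (d) and from $\sum\delta_n^{1/3}\leq\delta_0^{1/4}$. \qed

\section{Proof of the main Theorem}\label{sec:proof}

In both parts we first deform the given family $F$, as explained after Definition \ref{def:template}, so that it lies over $j^{r-1}f$. We then place ourselves in the setting of Subsection \ref{ssec:reduction}.

\subsection{Concave relations}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
Suppose $F$ is holonomic near $A$, and let $B\subset M\times K$ be compact. We will make $F$ holonomic near $A\cup B$, relative to $A$.

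Apply Proposition \ref{prop:bounds} to a compact neighbourhood $B'$ of $B$, obtaining $C$. By concavity, the zero section $\SK$ of $N|_C$ lies in $\SP$. Only now do we choose a small $\delta_0$, and then $(g,G)$ with $\varepsilon=\delta_0^2$.

Let $\chi$ be a cut-off that equals $1$ near $B$ and is supported in the interior of $B'$. Apply Proposition \ref{prop:correction} with
\[ f_0=g,\qquad U=\operatorname{int}B'\setminus A,\qquad s=\delta_0,\qquad E=\chi\,\Phi(j^rg)/\delta_0. \]
This is allowed because $E$ vanishes near $A$ and $|E|$ is bounded by a fixed multiple of $\delta_0$. The resulting family $\tilde f$ solves $\SR$ near $B$ and equals $f$ near $A$.

Over $B'$, the jet $j^r\tilde f$ is close to $G$. The two are therefore joined, near $B$, by $\pi((1-\tau)G+\tau j^r\tilde f)$ for $\tau\in[0,1]$. We concatenate this with the homotopy from $F$ to $G$, and cut off the time parameter outside a neighbourhood of $B$. The underlying sections move arbitrarily little as $\delta_0\to0$.

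If $M$ is closed, we take $B=M\times K$. In general we repeat the whole argument along an exhaustion by compact sets, relative to the part already solved and with summable $C^0$-errors.
\end{proof}

\subsection{Solutions together with a variation}

For part (ii) we have to start from an error pointing into $\SP$, and end with a regular solution. Both needs are met by the following relation, on pairs of sections:
\[ \hat\SR=\{(F,\dot F)\in\SR\times_MJ \,:\, \Phi'(F)\dot F\in\SP_F\}\subset J^r(M,\R^q\times\R^q). \]
It is open in $\SR\times_MJ$. It is thus a smooth relation, with the same non-characteristic covectors as $\SR$. Its solutions are the pairs $(f,\dot f)$ in which $\dot f$ certifies that $f$ is a regular solution.

\begin{lemma}\label{lem:hat}
If $\SR$ is non-degenerate, the pullback to $\hat\SR$ of a template $\SA$ for $\SR$ is a template.
\end{lemma}
\begin{proof}
Only ampleness needs proof. Let $\Sigma$ be a component of $\SA(\Xi)\cap\Pr_{\lambda,F}$, where $\ker\lambda\in\Xi$. Over $z\in\Sigma$, the corresponding principal slice of $\hat\SR$ consists of those $\dot z\in\dot F+\Pr_\lambda$ with $\Phi'(z)\dot z\in\SP_z$. This set is convex, and it is invariant under translation by $T_z\Sigma$. It is non-empty because $\lambda$ is non-characteristic. The part $\hat\Sigma$ of the slice lying over $\Sigma$ is therefore a component.

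Suppose a linear function $\alpha(z)+\beta(\dot z)$ is bounded above on $\hat\Sigma$. Then $\beta$ vanishes on every $T_z\Sigma$, so it is constant on $\Sigma$. As $\Sigma$ is ample, $\beta=0$. Then $\alpha$ is bounded above on $\Sigma$, so $\alpha=0$ as well. Hence $\hat\Sigma$ is ample.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Let $K$ be a disc, and let $F$ be a family of formal solutions consisting of regular solutions along $\partial K$. We must deform it, relative to $\partial K$, into a family of regular solutions. After reparametrising, we may assume that $F=j^rf$ is regular near a closed collar $K_0$ of $\partial K$.

The condition $L_f\dot f\in\SP$ is open in the parameter and convex in $\dot f$. A partition of unity on $K$ therefore gives a family $\dot f$ that satisfies it near $K_0$. For the same reason, and because $\Phi'(F)$ maps $V$ onto $N_F$, we can add to $j^r\dot f$ a section of $V$, vanishing near $M\times K_0$, to obtain a family $(F,\dot F)$ of formal solutions of $\hat\SR$.

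Apply Proposition \ref{prop:bounds} to $\hat\SR$, with $A=M\times K_0$ and $B=M\times K$. We obtain a compact set $\hat C\subset\hat\SR$, and we put
\[ \SK=\{(z,\Phi'(z)\dot z):(z,\dot z)\in\hat C\}\subset\SP. \]
Choose a small $\delta_0$, and then $(g,\dot g)$ and $(G,\dot G)$ with $\varepsilon=\delta_0^2$. Let $s:K\to[0,\delta_0]$ be continuous, zero near $\partial K$, and equal to $\delta_0$ outside $K_0$. Put
\[ f_0=g+s\dot g,\qquad z_0=j^rf_0. \]

We claim that $\Phi(z_0)=sE$ for a family $E$ of smooth sections of $N_{z_0}$. Where $s>0$ this defines $E$. Over $K_0$ the section $g=f$ is an exact solution, so
\[ E=\int_0^1\Phi'(j^rf+\tau s\,j^r\dot f)\,j^r\dot f\,d\tau, \]
and this formula extends $E$ continuously, with all its $x$-derivatives, to $\{s=0\}$. Outside $K_0$ we have $s=\delta_0$ and $|z_0-G-s\dot G|\leq2\delta_0^2$. In both cases, $|E-\Phi'(G)\dot G|$ and $|z_0-G|$ are bounded by $\delta_0$ times a constant that depends only on $\hat C$.

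For $\delta_0$ small, Proposition \ref{prop:correction} thus applies with $U=M\times K$. It gives a family $\tilde f$ of smooth solutions that equals $f$ near $\partial K$. The pair $(j^r\tilde f,j^r\dot g)$ lies in $\SR\times_MJ$, and its distance to $\hat C$ tends to zero with $\delta_0$. It therefore lies in $\hat\SR$, so every member of $\tilde f$ is regular. Finally, $F$ is homotopic to $G$, and $\pi((1-\tau)G+\tau j^r\tilde f)$ joins $G$ to $j^r\tilde f$. Both homotopies are constant near $\partial K$ and move the underlying sections arbitrarily little.
\end{proof}

\section{Non-examples}\label{sec:rigid}

\subsection{Rigid solutions}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Work in analytic coordinates centred at the base point of $F$, with $\lambda=dx_1$ non-characteristic. Write $\SR=\{\Phi=0\}$, where $\Phi$ is now an analytic submersion to a Euclidean space, and let $\sigma=\Phi'(\lambda^r\otimes\,\cdot\,)$.

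We first find a solution with a multiplier. Consider the system
\[ \partial_1^r\Phi(j^rf)=0,\qquad L_f^*\psi=0, \]
which has order $2r$ in $f$ and order $r$ in $\psi$. It is affine in $(\partial_1^{2r}f,\partial_1^r\psi)$. Up to sign, its coefficient matrix is
\[ \begin{pmatrix}\sigma&0\\ \psi\cdot\Phi''(\lambda^r\otimes\,\cdot\,,\lambda^r\otimes\,\cdot\,)&\sigma^T\end{pmatrix}. \]
This is invertible at $(F,\eta)$, since $\sigma$ is onto and the lower left block is definite on $\ker\sigma$. The surjectivity of $\sigma$ also lets us choose analytic Cauchy data on $\{x_1=0\}$ such that $j^rf(0)=F$, $\psi(0)=\eta$, and $\partial_1^j\Phi(j^rf)=0$ for $j<r$. The Cauchy--Kovalevskaya theorem now gives a local solution $f$ of $\SR$ with $L_f^*\psi=0$.

For large $\Lambda$, the quadratic form
\[ \mathsf Q(v)=-\eta\cdot\Phi''(F)(v,v)+\Lambda|\Phi'(F)v|^2 \]
is positive on all non-zero principal vectors, by hypothesis and compactness. The classical Plancherel argument gives a constant $c>0$ with $\int\mathsf Q(D^ru)\geq c\int|D^ru|^2$ for all compactly supported $u$.

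Suppose $f+u$ is a solution, where $u$ is supported in the ball of radius $\epsilon$ and $\|u\|_{C^r}\leq\epsilon$. Taylor expansion gives
\[ L_fu=-\tfrac12\Phi''(j^rf)(j^ru,j^ru)+O(|j^ru|^3). \]
In particular, $|L_fu|^2\leq C\epsilon^2|j^ru|^2$. Pairing the expansion with $\psi$ and integrating removes its left-hand side. Freezing coefficients and using Poincar\'e's inequality, we deduce that $\int\mathsf Q(D^ru)\leq C\epsilon\int|D^ru|^2$. Hence $u=0$ if $\epsilon$ is small, and $f$ is isolated.

Since $\SR\to X$ is a submersion, we can deform $j^rf$ inside the ball to a formal solution whose underlying section differs from $f$. The full $C^0$-close $h$-principle would yield a solution $g\neq f$ in the same formal class, and then a path of solutions from $f$ to $g$, fixed near the boundary. This is a contradiction.
\end{proof}

\subsection{Two examples on closed manifolds}

\begin{example}[Regularity is needed]\label{ex:spiral}
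Consider maps $u:S^1\to\C$ whose derivative lies on the spiral $\{e^{(1+i)\theta}-1:\theta\in\R\}$. The relation is ample and non-degenerate, and its formal solutions form a contractible space. Near $0$, the spiral lies strictly on one side of its tangent line. As $\int u'=0$, the constant maps form an open and closed set of solutions. They are not regular, by Lemma \ref{lem:multiplier}. Regular solutions exist by Theorem \ref{thm:main}, so the space of all solutions is disconnected.
\end{example}

\begin{example}[Non-degeneracy is needed]\label{ex:Lewy}
On $T^3$, let $Z=\partial_1+i(\cos x_1\,\partial_2+\sin x_1\,\partial_3)$. The fields $Z$, $\bar Z$ and $[Z,\bar Z]$ are everywhere independent. By H\"ormander's extension \cite{Ho} of Lewy's example \cite{Le}, each ball $B$ supports a smooth $g$ for which $Zu=g$ has no solution on $B$. By the open mapping theorem, the functions $g\in C^\infty(T^3,\C)$ for which there is a smooth solution on $B$ form a meagre set. By Baire's theorem, we can fix $g$ such that there is no smooth solution on any open set.

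Let $H:\R\to\C$ be smooth, with $H(\tau)=0$ for $\tau\leq1$ and $H(\tau)=\tau e^{i\tau}$ for $\tau\geq2$. Consider the equation
\[ Zu=g+H(|dv|^2),\qquad (u,v):T^3\to\C\times\R. \]
Every $\lambda$ with $\lambda(Z)\neq0$ is non-characteristic. The corresponding slices are affinely equivalent to the graphs of $\tau\mapsto H(|dv+\tau\lambda|^2)$, which are ample. So the configurations of such covectors form a template, and formal solutions clearly exist. But there is no smooth solution, because $Zu=g$ would hold near a maximum of $v$.
\end{example}

\section{h-Principle for distributions with prescribed Pfaffian}\label{sec:dist}

We now prove Theorem \ref{thm:dist}. In case (a), let $l=2$ and let $\SO$ be the hyperboloid $\{\det P=-\Delta(x)\}$. In case (b), let $l=4$ and let $\SO$ be the set of quartics equivalent to $P_0$. Let $\SR$ consist of the $1$-jets of distributions whose Pfaffian lies in $\SO$. We show that $\SR$ is a concave smooth relation admitting a template.

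\subsection{The geometry of the orbit}

\begin{lemma}\label{lem:orbit}
The set $\SO$ is an ample analytic hypersurface, and its second fundamental form is everywhere indefinite. If $a,a'\in\C^2$ are independent, the locus $\{P(a)=P(a')=0\}$ has codimension at least $2$ in $\SO$.
\end{lemma}
\begin{proof}
Each component of $\SO$ is an orbit of $\SL_2(\R)$ in case (a), and of $\R_{>0}\times\SL_2(\R)$ in case (b). The map $\gamma\mapsto([\gamma a],[\gamma a'])$ from $\SL_2(\C)$ to $(\C\mathbb P^1)^2$ is a submersion, so the preimage of a finite set has complex codimension $2$. This gives the last claim. The other claims are clear for the one-sheeted hyperboloid.

In case (b), $\SO$ is a hypersurface because stabilisers in $\GL_2(\R)$ are finite. Up to sign and an oriented change of variables, any of its points is
\[ P=x^3y+pxy^3+qy^4,\qquad 4p^3+27q^2\neq0. \]
The component of $P$ is a cone. Rescaling $y$ shows that its closure contains $x^3y$. Substituting $y\mapsto y+cx$, dividing by $|c|$, and letting $c\to\pm\infty$, we see that the closure contains $\pm x^4$. It therefore contains all fourth powers of linear forms, with both signs. These span, so the component is ample.

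The tangent space at $P$ is spanned by $xP_x$, $yP_x$, $xP_y$ and $yP_y$. It is annihilated by the functional $\eta$ whose values on $x^4,x^3y,x^2y^2,xy^3,y^4$ are
\[ 2p^3+12q^2,\quad pq,\quad -\tfrac23p^2,\quad -3q,\quad 2p. \]
Along the curve $P_\epsilon=P\big(x+\epsilon(\alpha x-\tfrac13p\gamma y),\,y+\epsilon\gamma x\big)$ in $\SO$, a direct computation gives
\[ \tfrac{d^2}{d\epsilon^2}\big|_{\epsilon=0}\,\eta(P_\epsilon)=6pq\,\alpha^2+\tfrac83(4p^3+27q^2)\,\alpha\gamma. \]
This quadratic form in $(\alpha,\gamma)$ is indefinite.
\end{proof}

\subsection{The template}

We let the variable $a$ of the pencil range over $\C^2\setminus0$. We use one elementary fact repeatedly; compare \cite{JZ}. If a skew form is extended from $H'$ to $H'\oplus\langle e\rangle$, its corank rises by one when $e$ pairs trivially with its kernel, and drops by one otherwise.

Call a subspace $H\subset\xi$ \emph{good} if $\omega(a)|_H$ has corank at most $2$ for all $a$, and at most $1$ for some $a$. In odd dimension this means that the corank is always $1$. In even dimension it means that the corank is $0$ except at finitely many points of $\C\mathbb P^1$, where it is $2$. The space $\xi$ is good, since $P$ has simple roots.

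Let $\SA$ consist of the pairs $(F,\Xi)$ such that, for each $S\subset\Xi$ with $|S|\leq2l$, the subspace
\[ H_S=\xi\cap\bigcap_{\tau\in S}\tau \]
has codimension $|S|$ in $\xi$ and is good. For $l=2$ this is the template of \cite[Section 10]{MP}.

The set $\SA$ is open and satisfies Property I. Goodness is Zariski open in $H$. Moreover, a generic hyperplane in a good $H$ is good: in even dimension it suffices that it contain none of the finitely many non-zero kernels, and in odd dimension that it miss one kernel. Property III follows.

\subsection{Principal slices}

Fix $(F,\Xi)\in\SA$ and $\tau=\ker\lambda\in\Xi$. Write $\xi'=\xi\cap\tau$ and $\xi=\xi'\oplus\langle e\rangle$. Along $\Pr_{\lambda,F}$ the curvature changes by arbitrary multiples of $\lambda$. So $\omega'=\omega|_{\xi'}$ is constant, while $\beta(a)=\omega(a)(e,\cdot)|_{\xi'}$ defines an affine surjection onto the pencils of $1$-forms on $\xi'$. Expanding the Pfaffian gives
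\[ P(a)=\beta(a)(k(a)), \]
where $k(a)$ is homogeneous of degree $l-1$ and spans $\ker\omega'(a)$.

At $F$, the kernels of $\omega$ at the $l$ roots $a_j$ of $P$ are independent planes, and $k(a_j)$ lies in the $j$-th plane. Hence the $l$ coefficients of $k$ are linearly independent, and $\beta\mapsto P$ is onto the space of binary forms of degree $l$.

It follows that $\SR$ is a smooth relation and that $\lambda$ is non-characteristic. The slice $\Sigma=\SR\cap\Pr_{\lambda,F}$ is the preimage of $\SO$ under an affine surjection. By Lemma \ref{lem:orbit}, $\Sigma$ is ample and $\SR$ is concave.

\begin{lemma}\label{lem:thin}
The complement of $\SA(\Xi)$ in $\Sigma$ has codimension at least $2$.
\end{lemma}
\begin{proof}
Consider $H=H_S$. If $H\subset\tau$, its goodness does not change along $\Sigma$. Otherwise $H'=H\cap\tau=H_{S\cup\{\tau\}}$ is good along all of $\Sigma$, and $H=H'\oplus\langle e+h\rangle$ for some $h\in\xi'$. If $H$ is not good, then $\beta$ satisfies two equations
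\begin{equation}\label{eq:two}
\beta(a)(v)+\omega'(a)(h,v)=0,\qquad \beta(a')(v')+\omega'(a')(h,v')=0,
\end{equation}
taken from a finite list, with $a\otimes v$ and $a'\otimes v'$ independent. Indeed, if $\dim H$ is odd, then $a=a'$ is one of the finitely many points where $\omega|_{H'}$ degenerates, and $v,v'$ is a basis of the kernel. If $\dim H$ is even, then $a,a'$ are any two fixed independent points, and $v,v'$ span the kernels of $\omega|_{H'}$ there.

The complex functionals of $\beta$ that factor through $P$ are spanned by the tensors $a\otimes k(a)$. They form the subspace $\Sym^l\C^2\subset\C^2\otimes\Sym^{l-1}\C^2$, whose only decomposable elements are the multiples of these tensors. Let $j$ be the dimension of its intersection with $\langle a\otimes v,a'\otimes v'\rangle$.

If $j=0$, the equations \eqref{eq:two} cut each fibre of $\beta\mapsto P$ in codimension at least $2$. If $j=1$, one combination of them is a non-constant affine function of $P$, and another is non-constant on each fibre. The former vanishes identically on no component of $\SO$, by ampleness, so the codimension is again at least $2$. If $j=2$, then $v$ and $v'$ are multiples of $k(a)$ and $k(a')$. The equations become $P(a)=P(a')=0$ with $a,a'$ independent, and Lemma \ref{lem:orbit} applies.
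\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem \ref{thm:dist}]
Removing a closed semi-algebraic set of codimension at least $2$ from a component of $\Sigma$ leaves a connected dense subset, which is still ample. By Lemma \ref{lem:thin}, $\SA$ satisfies Property II and is thus a template. The relation $\SR$ is concave and of first order, so Theorem \ref{thm:main}(i) applies.
\end{proof}

\end{document}
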